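\documentclass{amsart}
\usepackage{amsthm,amssymb}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\title[Almost Everywhere Regularity]{Almost Everywhere Regularity for Hypersurfaces Moving by Fully Nonlinear Curvature Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider hypersurfaces whose normal velocity is a uniformly elliptic function of the second fundamental form, continued past singularities by the level set method. We prove that almost every level set of a Lipschitz solution is a $C^{1,\alpha}$ moving hypersurface outside a closed set of measure zero. If the speed is smooth, the level set is smooth outside such a set.

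The speed need not be convex, concave, homogeneous, or variational, and it may depend on position, time, and the normal.
\end{abstract}

\maketitle

\section{Introduction}

The level set method of \cite{CGG} and \cite{ES1} continues mean curvature flow past singularities by moving all the level sets of a Lipschitz function at once. A priori, those level sets are merely closed sets. The basic regularity theorem, due to Ilmanen \cite{I} and to Evans and Spruck \cite{ES4}, says that almost every level set is smooth almost everywhere. Much more is known under further hypotheses, such as mean convexity \cite{W1}.

The existence and uniqueness theory of \cite{CGG} (see also \cite{G}) applies equally well when the speed is a nonlinear function of the curvatures. It leaves open whether the resulting level sets have any regularity. For anisotropic area functionals, varifold methods have recently been developed: see \cite{ADMS} for existence of flows and \cite{DFT} for regularity in the elliptic case. For general speeds, as far as we know, it has not been shown that a typical level set has any regular points after the first singular time.

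This paper proves almost everywhere regularity for all uniformly parabolic speeds. Let $F(x,t,\nu,A)$ be defined for $(x,t)\in\RR^{n+1}\times\RR$, unit vectors $\nu$, and symmetric matrices $A$ with $A\nu=0$. We assume that, for some $\Lambda\ge1$,
\begin{equation}\label{elliptic}
 \Lambda^{-1}\tr P\le F(x,t,\nu,A+P)-F(x,t,\nu,A)\le\Lambda\tr P
 \qquad(P\ge0,\ P\nu=0),
\end{equation}
and that, for all rotations $O$,
\begin{equation}\label{lipschitz}
\begin{gathered}
 |F(x,t,\nu,0)|\le\Lambda,\\
 |F(y,s,O\nu,OAO^T)-F(x,t,\nu,A)|\le\Lambda(1+|A|)\bigl(|x-y|+|t-s|+|O-I|\bigr).
\end{gathered}
\end{equation}
The level set equation is
\begin{equation}\label{pde}
 u_t=|Du|\,F\Bigl(x,t,\frac{Du}{|Du|},\frac{(D^2u)^\top}{|Du|}\Bigr),
\end{equation}
where $(D^2u)^\top$ is the restriction of the Hessian to $(Du)^\perp$. It says that each level set moves with velocity $-F\nu$, where $\nu$ is its normal and $A$ is its second fundamental form.

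Mean curvature flow is the case $F=\tr A$. Other examples are anisotropic flows with mobility and forcing, and symmetric functions $f$ of the principal curvatures with $\partial f/\partial\kappa_i$ between two positive constants. For instance, one may add any one of the ordered principal curvatures to the mean curvature.

We call a point of $M=\{u=c\}$ {\bf regular} if near that point, after a rotation of space, $M$ is the graph $x_{n+1}=w(x_1,\dots,x_n,t)$ of a function of parabolic class $C^{1,\alpha}$, and $u-c$ has opposite signs on the two sides. The remaining points form the {\bf singular set}, which is relatively closed.

\begin{theorem}[Partial Regularity Theorem]\label{main}
There is an $\alpha=\alpha(n,\Lambda)>0$ such that the following holds. Suppose that $F$ satisfies \eqref{elliptic} and \eqref{lipschitz}. Let $u$ be a continuous viscosity solution of \eqref{pde} in an open set $\Omega\subset\RR^{n+1}\times\RR$, with $Du\in L^\infty_{\rm loc}(\Omega)$. Then for almost every $c$:
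\begin{enumerate}
\item The singular set of $\{u=c\}$ has $(n+2)$-dimensional parabolic Hausdorff measure zero. In particular, at almost every time it has $\Hh^n$ measure zero.
\item The regular points are dense in $\{u=c\}$.
\end{enumerate}
If $F$ is smooth, the same is true with $C^\infty$ in place of $C^{1,\alpha}$.
\end{theorem}

Here $n+2$ is the parabolic dimension of a smooth moving hypersurface. The class $C^{1,\alpha}$ is natural because solutions of fully nonlinear uniformly elliptic equations need not be $C^2$ \cite{NV}. We do not estimate the dimension of the singular set.

\begin{corollary}\label{applications}
Suppose in addition that $F=F(\nu,A)$.
\begin{enumerate}
\item Let $\Sigma$ be a smooth, closed, embedded hypersurface. Then the conclusions of Theorem~\ref{main} hold, on all of $\{t>0\}$, for the level set flow of almost every hypersurface parallel to $\Sigma$.
\item If a flow has a locally Lipschitz arrival time $T$, meaning that $T(x)-t$ solves \eqref{pde}, then the conclusions hold for that flow itself.
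\end{enumerate}
\end{corollary}

Indeed, in (1) we solve \eqref{pde} by \cite{CGG}, with a truncated signed distance to $\Sigma$ as initial data. Comparison with translates shows that the solution is $1$-Lipschitz in $x$. In (2), the level sets are time translates of each other, so what holds for one holds for all.

We now recall how the theorem is proved for mean curvature flow. One shows that almost every level set is a unit density Brakke flow, and then applies Brakke's regularity theorem \cite{B}, \cite{KT}, \cite{DGS}. Both steps depend on the first variation of area, and the second uses a monotonicity formula to pass area bounds to smaller scales. Neither tool is available for \eqref{pde}. The regularity theory of fully nonlinear equations (\cite{C2}, \cite{LW}, \cite{S}, \cite{YW}) needs neither, but it applies to graphs. A level set lying in a thin slab might instead consist of several sheets joined by small necks and folds. The problem is therefore to show that the level set is a graph.

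To do that, consider the sets $X=\{u\ge c+\delta\}$ and $Y=\{u\le c-\delta\}$. We translate $X$ upward by $s$, and try to show that it stays at distance comparable to $s$ from $Y$. For $s\le\delta$, this follows from the Lipschitz bound. We then increase $s$ geometrically, using two facts.

The first is an avoidance principle with a gain: if the set where two flows nearly realize their distance has small projections, then the distance is larger in the interior. The second is that each point where the translate of $X$ comes too near $Y$ produces a ball of radius roughly $s$ between $X$ and $Y$. For typical $c$, the volume between $X$ and $Y$ is $O(\delta)$, so the projections have measure roughly $\delta/s$. This bound improves as $s$ grows, and the iteration reaches a scale independent of $\delta$.

Several ingredients have precedents. For smooth mean curvature flows, Colding and Minicozzi \cite{CM} proved a differential inequality for the distance like the one in Proposition~\ref{distance}. White \cite{W2} proved avoidance for noncompact flows using uniform information only where the distance is nearly attained. Cones of translations and balls of variable radius appear in Caffarelli's work on free boundaries \cite{C1}. The iteration is of De Giorgi type; compare Bellettini's iteration for the tilt of a stable minimal hypersurface \cite{Be}. Our barrier is a sum of functions constructed by Krylov \cite[\S2.2]{K1}.

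Notation and standard facts occupy Sections~\ref{conventions} and~\ref{prelim}. In Section~\ref{main-section}, Theorem~\ref{main} is deduced from a local statement, the Cone Theorem, which is proved in Section~\ref{cone-section} by the iteration just described. The avoidance principle is proved in Sections~\ref{distance-section} and~\ref{gap-section}. Smooth speeds are treated in Section~\ref{smooth-section}.

\section{Conventions}\label{conventions}

We write $N=n+1$ and $x=(x',x_N)$. For $X\subset\RR^N\times\RR$, we let $X(t)=\{x:(x,t)\in X\}$. The distance from $x$ to a set $Y(t)$ is $d(x,Y(t))$; it is infinite if the set is empty. Lebesgue measure is denoted by $|\cdot|$. For $Z=(x,t)$, let
\[
 Q_r(Z)=B(x,r)\times(t-r^2,t+r^2),\qquad Q_r=Q_r(0,0).
\]
These are the balls of the parabolic metric, and $\Pp$ denotes $(n+2)$-dimensional Hausdorff measure for that metric.

The constants $C$, $c_0$, $c_1$, $c_2$ are positive and depend only on $n$ and $\Lambda$. The value of $C$ may change from line to line.

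We write the right side of \eqref{pde} as $G(x,t,Du,D^2u)$. For $p\ne0$, the function $G(x,t,p,\cdot)$ depends only on the restriction of its argument to $p^\perp$, and it satisfies \eqref{elliptic}. Also,
\begin{equation}\label{growth}
 |G(x,t,p,A)|\le C(|p|+|A|).
\end{equation}
A {\bf solution} is a continuous viscosity solution of \eqref{pde}, with $G$ replaced by its semicontinuous envelopes at $p=0$, for some $F$ satisfying \eqref{elliptic} and \eqref{lipschitz}.

We let $\Aa_\nu$ be the set of symmetric matrices $a$ such that $a\nu=0$ and $\Lambda^{-1}I\le a\le\Lambda I$ on $\nu^\perp$. We let $\Aa$ be the union of the $\Aa_\nu$ over all unit vectors $\nu$.

\section{Preliminaries}\label{prelim}

The class of solutions is preserved by rotations of space, by multiplying $u$ by a constant, and, for $0<r\le1$, by the rescaling
\begin{equation}\label{rescale}
 \tilde u(x,t)=r^{-1}\bigl(u(x_0+rx,t_0+r^2t)-c\bigr).
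\end{equation}
(The speed for $\tilde u$ is $rF(x_0+rx,t_0+r^2t,\nu,A/r)$.)

A continuous nondecreasing function of a solution solves the same equation \cite{CGG}, \cite[Chapter 4]{G}. Taking monotone limits gives:
\begin{equation}\label{indicators}
 \text{$1_{\{u\ge c\}}$ is a subsolution, and $1_{\{u>c\}}$ is a supersolution.}
\end{equation}

\begin{lemma}[Shrinking Ball Lemma]\label{ball}
Let $u$ be a solution near $\overline B(x_0,r)\times[t_0,t_0+r^2]$, where $r\le1$. If $u(\cdot,t_0)\le c$ on $\overline B(x_0,r)$, then
\[
 u\le c\quad\text{on }B(x_0,r/2)\times[t_0,t_0+c_0r^2].
\]
The same holds with both inequalities reversed.
\end{lemma}

\begin{proof}
Let $\psi=|x-x_0|^2+K(t-t_0)$, where $K\ge1$, and let $\delta>0$. Suppose that the minimum of $\psi$ over the part of $\{u\ge c+\delta\}$ in the cylinder is less than $r^2$. Then it is attained in the interior, and $1_{\{u\ge c+\delta\}}-\psi$ has a local maximum there. By \eqref{indicators} and \eqref{growth}, $K\le C$. Thus we may fix $K>C$ and take $c_0=1/(2K)$. For the last assertion, consider $-u$.
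\end{proof}

For a finite measure $\mu$ on spacetime, let
\[
 \Theta(\mu,Z)=\limsup_{r\to0}r^{-(n+2)}\mu(\overline Q_r(Z)).
\]
The Vitali covering lemma gives
\begin{equation}\label{vitali}
 \Pp\{Z:\Theta(\mu,Z)>\tau\}\le C\tau^{-1}\mu(\RR^N\times\RR).
\end{equation}
Slicing a cover by cylinders shows that
\begin{equation}\label{slices}
 \text{if $\Pp(E)=0$, then $\Hh^n(E(t))=0$ for almost every $t$.}
\end{equation}

The next lemma is the perturbation argument of Caffarelli \cite{C2} and Wang \cite{LW}, in the form we need.

\begin{lemma}\label{holder}
There are $\kappa,\alpha>0$, depending only on $n$ and $\Lambda$, for which the following is true. Let $H$ be a function of symmetric $n\times n$ matrices that satisfies the ellipticity condition \eqref{elliptic}. If $w$ is continuous and
\[
 |w_t-H(D^2w)|\le\kappa|D^2w|+K
\]
in the viscosity sense for some constant $K$, then $w$ is locally $C^{1,\alpha}$.
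\end{lemma}

\begin{proof}
By absorbing $H(0)$ into $K$ and scaling, we can assume that $H(0)=0$, that $K\le\kappa$, and that $|w|\le1$ on the unit backward cylinder.

Consider a sequence of such functions with $\kappa\to0$. They satisfy Pucci's extremal inequalities with uniform constants. By the Krylov--Safonov estimate, a subsequence converges locally uniformly to a solution of $w_t=H_\infty(D^2w)$, where $H_\infty$ satisfies \eqref{elliptic}. Such solutions have interior $C^{1,\bar\alpha}$ estimates depending only on $n$ and $\Lambda$ \cite{LW}.

Fix $\alpha<\bar\alpha$. It follows that there are $\lambda\in(0,1)$ and $\kappa>0$ such that every normalized $w$ is within $\lambda^{1+\alpha}$ of an affine function $L(x')$, with coefficients bounded by $C$, on the backward cylinder of radius $\lambda$. The function $\lambda^{-1-\alpha}(w-L)(\lambda x',\lambda^2t)$ satisfies the same normalized hypotheses, with $H$ replaced by $\lambda^{1-\alpha}H(\lambda^{\alpha-1}\,\cdot\,)$. Iterating at each point proves the lemma.
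\end{proof}

\section{The Partial Regularity Theorem}\label{main-section}

The proof rests on the following local result, which is proved in \S\ref{cone-section}.

\begin{theorem}[Cone Theorem]\label{cone}
Given $V<\infty$ and $\theta\in[1/2,1)$, there are positive constants $\eta=\eta(n,\Lambda,V,\theta)$ and $\sigma_*=\sigma_*(n,\Lambda,\theta)$ such that the following holds. Let $u$ be a solution in $Q_2$ with $|Du|\le1$, and let $e$ be a unit vector. Suppose that there are arbitrarily small $\delta>0$ for which the set $U=Q_2\cap\{|u|<\delta\}$ satisfies
\begin{equation}\label{hypotheses}
 |U|\le V\delta,\qquad \int_U(|Du|-e\cdot Du)\,dx\,dt\le\eta\delta.
\end{equation}
If $(x,t)\in Q_{1/2}$ and $u(x,t)>0$, then
\[
 u(\cdot,t)\ge0\quad\text{on $\overline B(x+se,\theta s)$, for $0<s\le\sigma_*$.}
\]
\end{theorem}

By the coarea formula, the second inequality in \eqref{hypotheses} says that the oriented tilt excess of the levels near $0$ is small on average.

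\begin{proof}[Proof of Theorem~\ref{main}, except for the assertion about smooth $F$]
Fix $\theta<1$, depending only on $n$ and $\Lambda$, so close to $1$ that
\[
 \ell:=\theta^{-1}\sqrt{1-\theta^2}
\]
is at most $1$ and is small enough for Claim~\ref{claim-holder} below.

We can cover $\Omega$ by countably many cylinders $W$ with compact closure in $\Omega$, so it suffices to work in one of them. We may assume that $|Du|\le1$ on $W$.

By mollifying $Du/|Du|$ (taken to be $0$ where $Du=0$), we obtain continuous vector fields $\xi_j$ with $|\xi_j|\le1$ such that the nonnegative functions
\[
 f_j=|Du|-\xi_j\cdot Du\qquad(j\ge1)
\]
satisfy $\sum_{j\ge1}\int_Wf_j<\infty$. Let $f_0=1$. Since monotone functions are differentiable almost everywhere, the limits
\[
 g_j(c)=\lim_{\delta\to0}\frac1\delta\int_{W\cap\{|u-c|<\delta\}}f_j\qquad(j\ge0)
\]
exist and are finite for almost every $c$, and $\int g_j\,dc\le2\int_Wf_j$. Hence $g_j(c)\to0$ as $j\to\infty$, for almost every $c$.

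Each value of $u$ at a local maximum in spacetime is the maximum of $u$ over a rational ball, and similarly for minima. Thus there are only countably many local extreme values. From now on we fix a $c$ that is not one of them, for which all the $g_j(c)$ exist and are finite, and for which $g_j(c)\to0$. Let $M=W\cap\{u=c\}$.

Choose $\delta_i\to0$ so that, for every $j\ge0$, the measures
\[
 \delta_i^{-1}f_j\,1_{W\cap\{|u-c|<\delta_i\}}\,dx\,dt
\]
converge weakly on $\overline W$ to a measure $\mu_j$. The total mass of $\mu_j$ is $g_j(c)$.

\begin{claim}\label{claim-typical}
For $\Pp$-almost every $Z\in M$, some rescaling \eqref{rescale} of $u$ about $Z$ satisfies the hypotheses of the Cone Theorem for some $V$ and $e$.
\end{claim}

\begin{proof}
For positive integers $k$, let
\[
 V_k=2^{n+2}(k+1),\qquad \eta_k=\eta(n,\Lambda,V_k,\theta),\qquad \tau_k=2^{-n-4}\eta_k.
\]
By \eqref{vitali}, the set $\{\Theta(\mu_0,\cdot)=\infty\}$ is $\Pp$-null. So is $\bigcap_{j\ge1}\{\Theta(\mu_j,\cdot)>\tau_k\}$ for each $k$, since $g_j(c)\to0$. Thus for almost every $Z$, there are $k$ and $j\ge1$ with
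\[
 \Theta(\mu_0,Z)\le k,\qquad\Theta(\mu_j,Z)\le\tau_k.
\]

Write $\xi_j(Z)=be$, where $0\le b\le1$ and $|e|=1$. For every vector $p$,
\[
 |p|-be\cdot p=(1-b)|p|+b(|p|-e\cdot p)\ge\tfrac12(|p|-e\cdot p).
\]
Hence on $Q_{2r}(Z)$,
\[
 |Du|-e\cdot Du\le2f_j+2\omega(r),\qquad\text{where }\omega(r)=\osc_{Q_{2r}(Z)}\xi_j.
\]
Rescale by $r$ and take $\delta=\delta_i/r$. After division by $\delta$, the left sides in \eqref{hypotheses} have upper limits (as $i\to\infty$) at most
\[
 \frac{\mu_0(\overline Q_{2r}(Z))}{r^{n+2}}
 \qquad\text{and}\qquad
 \frac{2\mu_j(\overline Q_{2r}(Z))+2\omega(r)\mu_0(\overline Q_{2r}(Z))}{r^{n+2}}.
\]
For small $r$, these are less than $V_k$ and $\eta_k$.
\end{proof}

Fix such a $Z$. After rescaling and rotating, $Z=(0,0)$, $c=0$, and $e$ is the $N$th coordinate vector.

\begin{claim}\label{claim-graph}
Near the origin, $M$ is the graph of a continuous function $w(x',t)$ that is $\ell$-Lipschitz in $x'$. Furthermore, $u>0$ above the graph and $u<0$ below it.
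\end{claim}

\begin{proof}
A nonzero vector $v$ with $v_N\ge\ell|v'|$ lies in $\overline B(se,\theta s)$ for
\[
 s=|v|^2/v_N\le|v|/\sqrt{1-\theta^2}.
\]
By the Cone Theorem, there is therefore an $r_0\in(0,1/8)$ such that, for $x,y\in B(0,4r_0)$ and $|t|<r_0^2$,
\[
 u(y,t)>0\text{ and }x_N-y_N\ge\ell|x'-y'|\quad\Longrightarrow\quad u(x,t)\ge0.
\]
Let
\[
 \tilde w(x',t)=\inf\{y_N+\ell|x'-y'|:y\in B(0,4r_0),\ u(y,t)>0\}.
\]
Then in $B(0,4r_0)$ we have $u\le0$ where $x_N<\tilde w$, and $u\ge0$ where $x_N>\tilde w$. Let $w$ be the truncation of $\tilde w$ to $[-r_0,r_0]$. It is $\ell$-Lipschitz in $x'$.

Suppose that $|x'|<r_0$, that $0<h\le r_0/2$, and that $t,t'\in(-r_0^2,r_0^2)$ satisfy $0<t'-t<c_0h^2$. We assert that
\begin{equation}\label{time}
 |w(x',t')-w(x',t)|\le3h.
\end{equation}
To bound $w(x',t')$ from below, we may assume that $w(x',t)>-r_0$. Let $p=(x',w(x',t)-3h)$. The ball $\overline B(p,h)$ lies in $B(0,4r_0)$ and below the graph of $\tilde w(\cdot,t)$. By Lemma~\ref{ball}, $u\le0$ in a spacetime neighborhood of $(p,t')$. Since $0$ is not a local maximum value, $u(p,t')<0$. Thus $\tilde w(x',t')\ge p_N$, and so $w(x',t')\ge p_N$. The upper bound is proved in the same way.

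By \eqref{time}, $w$ is continuous. Within the box $|x'|<r_0$, $|x_N|<r_0$, $|t|<r_0^2$, the set $\{x_N<w\}$ is therefore open. Since $u\le0$ on it and $0$ is not a local maximum value, $u<0$ on it. Likewise $u>0$ on $\{x_N>w\}$. As $u(0,0)=0$, we have $w(0,0)=0$, and the claim follows.
\end{proof}

\begin{claim}\label{claim-holder}
If $\ell$ is sufficiently small, then $w$ is $C^{1,\alpha}$ near the origin.
\end{claim}

\begin{proof}
Testing the functions in \eqref{indicators} with $x_N-\phi(x',t)$ shows that $w$ is a viscosity solution of
\begin{equation}\label{graph}
 w_t=-G\bigl((x',w),t,(-Dw,1),-D^2w\bigr),
\end{equation}
where $D^2w$ is extended by zeros to an $N\times N$ matrix. A test function touching $w$ has gradient at most $\ell$ at the point of contact. Let $H(A)=-F(0,0,e,-A)$. By \eqref{elliptic} and \eqref{lipschitz},
\[
 |w_t-H(D^2w)|\le C\ell\,(1+|D^2w|)
\]
in the viscosity sense in a small neighborhood of the origin. If $C\ell\le\kappa$, Lemma~\ref{holder} applies.
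\end{proof}

Claims \ref{claim-typical}--\ref{claim-holder} and \eqref{slices} prove assertion (1) of the theorem. Assertion (2) then follows from the next claim.

\begin{claim}\label{claim-dense}
Every nonempty relatively open subset of $M$ has positive $\Pp$ measure.
\end{claim}

\begin{proof}
Let $(x_0,t_0)\in M$, let $r$ be small, and let $t_1=t_0-c_0r^2/2$. The function $u(\cdot,t_1)-c$ takes both signs on $\overline B(x_0,r)$. Otherwise $c$ would be a local extreme value, by Lemma~\ref{ball}. Thus there are two congruent balls in $B(x_0,2r)$ on which $u-c$ has opposite signs at all times $t$ near $t_1$. Every segment joining the two balls meets $M(t)$. Hence $\Hh^n(M(t)\cap B(x_0,2r))>0$ for those $t$. Now use \eqref{slices}.
\end{proof}

This proves Theorem~\ref{main} in the class $C^{1,\alpha}$.
\end{proof}

\section{The Cone Theorem}\label{cone-section}

For $1\le i\le N$, let $\pi_i:\RR^N\times\RR\to\RR^n\times\RR$ be the projection that deletes $x_i$. For a compact subset $E$ of spacetime, let
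\[
 \|E\|=\sum_{i=1}^N|\pi_i(E)|.
\]
We use the following avoidance principle, which is proved in \S\ref{gap-section}.

\begin{theorem}[Gap Theorem]\label{gap}
There is a small constant $c_1>0$ such that the following holds. Let $u$ be a solution in $Q_2$, let $\delta>0$, and let $X=\{u\ge\delta\}$ and $Y=\{u\le-\delta\}$. Suppose that
\[
 \tfrac12\le R-\rho<R\le1,\qquad0<r\le c_1\rho,\qquad v\in\RR^N,\quad|v|\le2r,
\]
and that $d(x+v,Y(t))\ge r/5$ for all $(x,t)\in X\cap\overline Q_R$. Let $E$ be the compact set
\[
 E=\{(x,t)\in X\cap\overline Q_R: d(x+v,Y(t))\le(1+\rho)r\}.
\]
If $\|E\|<(c_1\rho^3)^N$, then $d(x+v,Y(t))>r$ for all $(x,t)\in X\cap\overline Q_{R-\rho}$.
\end{theorem}

The essential point is that the smallness required of $E$ does not depend on $r$.

\begin{proof}[Proof of Theorem~\ref{cone}]
Let $\beta=(1-\theta)/4$, and choose $\sigma_*>0$ so that
\[
 \sqrt{\sigma_*}\le\min\{\beta/20,\ c_1/2\}.
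\]
Fix a $\delta\le\sigma_*$ for which \eqref{hypotheses} holds, and let $X=\{u\ge\delta\}$ and $Y=\{u\le-\delta\}$. Define
\[
 \sigma_k=(5/4)^k\delta,\qquad\rho_k=\frac{\beta}{2(k+2)^2}+\sqrt{\sigma_k}.
\]
Let $k_*$ be the first integer with $\sigma_{k_*}>\sigma_*$. Then
\[
 \sum_{k<k_*}\rho_k\le\beta/2+10\sqrt{\sigma_*}\le\beta.
\]
Let $\theta_0=1-2\beta$ and $R_0=1$, and let
\[
 \theta_{k+1}=\theta_k-2\rho_k,\qquad R_{k+1}=R_k-2\rho_k.
\]
Thus $\theta_k\ge\theta$ and $R_k\ge3/4$ for $k\le k_*$. We prove by induction on $k\le k_*$ that
\begin{equation}\label{induction}
 d(x+se,Y(t))>\theta_ks\qquad\text{for $(x,t)\in X\cap\overline Q_{R_k}$ and $0<s\le\sigma_k$.}
\end{equation}
Since $|Du|\le1$, the sets $X(t)$ and $Y(t)$ are at least $2\delta$ apart. This gives the case $k=0$.

Suppose that \eqref{induction} holds for some $k<k_*$. To prove it for $k+1$, we need only consider $\sigma_k<s\le\sigma_{k+1}$. We apply the Gap Theorem with
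\[
 \rho=\rho_k,\qquad R=R_k-\rho,\qquad v=se,\qquad r=\theta_{k+1}s.
\]
We have $s\le2\sigma_k\le2\sqrt{\sigma_*}\,\rho$. Hence $r\le c_1\rho$ and $3s\le\rho$. Also $|v|\le2r$. For $(x,t)\in X\cap\overline Q_R$, the inductive hypothesis gives
\[
 d(x+se,Y(t))\ge\theta_k\sigma_k-(s-\sigma_k)\ge\sigma_k/4\ge r/5.
\]
It remains to bound $\|E\|$.

If $(x,t)\in E$, there is a $y\in Y(t)$ with
\begin{equation}\label{pair}
 |x+se-y|\le(1+\rho)(\theta_k-2\rho)s\le(\theta_k-\rho)s.
\end{equation}
In particular, $|x-y|\le2s$. Note also that $B(x,3s)\times\{t\}\subset\overline Q_{R_k}$.

\begin{claim}\label{claim-volume}
If $(x,t)\in E$, then $|U(t)\cap B(x,3s)|\ge(\rho s)^N/C$.
\end{claim}

\begin{proof}
Let $z$ be within $\rho s/2$ of the midpoint $(x+y)/2$. Then $z\in B(x,3s)$, and by \eqref{pair},
\[
 |x+\tfrac s2e-z|\le\theta_k\tfrac s2,\qquad|z+\tfrac s2e-y|\le\theta_k\tfrac s2.
\]
Since $s/2\le\sigma_k$, we can use \eqref{induction} with $s/2$ in place of $s$. The first inequality shows that $z\notin Y(t)$, and the second shows that $z\notin X(t)$. Thus $z\in U(t)$.
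\end{proof}

\begin{claim}\label{claim-excess}
If $(x,t)\in E$, then
\[
 \int_{U(t)\cap B(x,3s)}(|Du|-e\cdot Du)\ge\beta\delta^N/C.
\]
\end{claim}

\begin{proof}
Let $\omega=(y-x)/|y-x|$. By \eqref{pair}, the angle between $\omega$ and $e$ is acute and has sine at most $\theta_0$. Hence $p\cdot\omega\le0$ implies $p\cdot e\le\theta_0|p|$. It follows that
\begin{equation}\label{angle}
 |p|-e\cdot p\ge2\beta\,(-p\cdot\omega)_+\qquad\text{for all $p$.}
\end{equation}
For $\zeta\perp\omega$ with $|\zeta|\le\delta/2$, consider the segment from $x+\zeta$ to $y+\zeta$. It lies in $B(x,3s)$. The function $u(\cdot,t)$ is at least $\delta/2$ at its first endpoint and at most $-\delta/2$ at the other. Thus, for almost every $\zeta$, the integral of $(-Du\cdot\omega)_+$ over the part of the segment in $U(t)$ is at least $\delta$. Integrate in $\zeta$ and use \eqref{angle}.
\end{proof}

For each $t$, choose a maximal subset of $E(t)$ whose points are at least $6s$ apart, and let $J$ be the number of its points. The balls of radius $6s$ about these points cover $E(t)$. Thus each coordinate projection of $E(t)$ has $n$-dimensional measure at most $CJs^n$. The balls of radius $3s$ are disjoint, so by the two claims,
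\[
 J\le\frac{C|U(t)|}{(\rho s)^N}
 \qquad\text{and}\qquad
 J\le\frac{C}{\beta\delta^N}\int_{U(t)}(|Du|-e\cdot Du).
\]
Integrating the resulting bounds on the projections over $t$, and using \eqref{hypotheses}, gives
\[
 \|E\|\le C\min\Bigl\{\frac{V\delta}{\rho^Ns},\ \frac{\eta s^n}{\beta\delta^n}\Bigr\}
 \le C\min\bigl\{V(4/5)^k\rho_k^{-N},\ \eta\beta^{-1}(5/4)^{nk}\bigr\}.
\]
Recall that $\rho_k\ge\beta/(2(k+2)^2)$. Thus there is a $k_0=k_0(n,\Lambda,V,\theta)$ such that the first bound is less than $(c_1\rho_k^3)^N$ for all $k\ge k_0$. We then choose $\eta$ so that the second bound is less than $(c_1\rho_k^3)^N$ for all $k<k_0$. Neither choice depends on $\delta$. The Gap Theorem now gives \eqref{induction} for $k+1$.

Finally, suppose that $(x,t)\in Q_{1/2}$ and that $u(x,t)>0>u(y,t)$. We can take $\delta$ so small that $x\in X(t)$ and $y\in Y(t)$. By \eqref{induction} with $k=k_*$, we have $|x+se-y|>\theta s$ for $0<s\le\sigma_*$.
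\end{proof}

\section{The Distance Between Two Level Sets}\label{distance-section}

Let $u$, $X$, and $Y$ be as in the Gap Theorem. The next proposition says that the distance from a translate of $X$ to $Y$ is a supersolution of an equation that is uniformly parabolic along some hyperplane. We have no control over which hyperplane.

\begin{proposition}\label{distance}
Let $\phi(x,t)$ be smooth and let $v\in\RR^N$. Suppose that the restriction of
\[
 \Psi(x,y,t)=|x+v-y|-\phi(x,t)
\]
to $\{(x,y,t):x\in X(t),\ y\in Y(t)\}$ has a local minimum at $(x_0,y_0,t_0)$. Let
\[
 d=|x_0+v-y_0|,\qquad\gamma=d+|D\phi(x_0,t_0)|.
\]
Suppose that $d>0$, that $|v|\le10d$, and that $\gamma\le c_2$, where $c_2$ is sufficiently small. Then there is an $a\in\Aa$ such that
\[
 \phi_t-\tr(aD^2\phi)\ge-C\gamma^2/d\qquad\text{at }(x_0,t_0).
\]
\end{proposition}

\begin{proof}
All derivatives of $\phi$ are evaluated at $(x_0,t_0)$. Let
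\[
 q=(x_0+v-y_0)/d,\qquad p=q-D\phi,\qquad\nu=p/|p|.
\]
Choose a rotation $O$ with $Oq=\nu$ and $|O-I|\le C\gamma$. Choose $a\in\Aa_\nu$ to maximize $-\tr(aD^2\phi)$.

The function
\[
 1_{\{u\ge\delta\}}(x,t)-1_{\{u>-\delta\}}(y,t)-\Psi(x,y,t)
\]
has an unconstrained local maximum at $(x_0,y_0,t_0)$. We apply the parabolic theorem on sums \cite[Theorem 8.3]{CIL}. Its boundedness hypothesis holds by \eqref{indicators} and \eqref{growth}. For each $\epsilon>0$, it gives symmetric matrices $A_1$ and $A_2$ such that
\begin{equation}\label{sums-one}
 -\phi_t\le G(x_0,t_0,p,A_1)-G(y_0,t_0,q,A_2)
\end{equation}
and such that, for all vectors $\xi$ and $\zeta$,
\begin{equation}\label{sums-two}
 A_1(\xi,\xi)-A_2(\zeta,\zeta)\le\frac{|\xi-\zeta|^2}{d}-D^2\phi(\xi,\xi)+\epsilon(|\xi|^2+|\zeta|^2).
\end{equation}

Let $S$ be the restriction of $A_2$ to $q^\perp$, with eigenvalues $s_1,\dots,s_n$. Let $T$ be the symmetric map of $q^\perp$ with the same eigenvectors and with eigenvalues
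\[
 \tau_i=\tfrac14\operatorname{sign}(s_i)\min\{d|s_i|,1\}.
\]
Since $|\tau_i|\le1/4$ and $|\tau_i|\le d|s_i|/4$,
\[
 s_i(1-\tau_i)^2+2\tau_i^2/d\le s_i-2s_i\tau_i+\tfrac14s_i\tau_i+\tfrac12s_i\tau_i\le s_i-s_i\tau_i.
\]
For $h\perp q$, put $\xi=Oh$ and $\zeta=h-Th$ in \eqref{sums-two}. Then $|\xi-\zeta|^2\le2|Th|^2+C\gamma^2|h|^2$. Hence, as quadratic forms on $\nu^\perp$,
\[
 A_1\le O(S-ST)O^T-D^2\phi+C(\gamma^2/d+\epsilon)I.
\]
Now $ST\ge0$, so \eqref{elliptic} and the choice of $a$ give
\[
 G(x_0,t_0,p,A_1)\le G(x_0,t_0,p,OSO^T)-\Lambda^{-1}\sum_is_i\tau_i-\tr(aD^2\phi)+C(\gamma^2/d+\epsilon).
\]
Since $|x_0-y_0|\le11\gamma$ and $\bigl||p|-1\bigr|\le\gamma$, conditions \eqref{elliptic} and \eqref{lipschitz} also give
\[
 G(x_0,t_0,p,OSO^T)\le G(y_0,t_0,q,A_2)+C\gamma\Bigl(1+\sum_i|s_i|\Bigr).
\]
Combining these with \eqref{sums-one}, and using $\gamma\le\gamma^2/d$, we get
\[
 -\phi_t+\tr(aD^2\phi)\le C(\gamma^2/d+\epsilon)+\sum_i\Bigl(C\gamma|s_i|-\frac1{4\Lambda}\min\{ds_i^2,|s_i|\}\Bigr).
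\]
If $d|s_i|\ge1$, the $i$th summand is negative, provided $c_2$ is small. If $d|s_i|<1$, it is at most $C\gamma^2/d$, by completing the square. Now let $\epsilon\to0$.
\end{proof}

\section{The Gap Theorem}\label{gap-section}

We need a small function that is a strict supersolution on $E$ for all $a\in\Aa$ simultaneously. We build it from one function for each coordinate projection. These functions are Krylov's \cite[\S2.2]{K1}; we include a construction.

\begin{lemma}[Barrier Lemma]\label{barrier}
Suppose that $E\subset\overline Q_1$ is compact and that $\|E\|<m^N$, where $m>0$. Then there is a smooth function $z\ge0$ on $\overline Q_1$ such that $z+|Dz|\le Cm$ and
\[
 z_t-\tr(aD^2z)\ge1\qquad\text{on $E$, for every $a\in\Aa$.}
\]
\end{lemma}

\begin{proof}
Fix $i$, and let $D=B^n(0,3)\times(-2,2)\subset\RR^n\times\RR$. Choose $f\in C_c^\infty(D)$ such that $0\le f\le1$, $f=1$ near $\pi_i(E)$, and $\int f^N<m^N$. For each positive integer $j$, consider the uniformly parabolic Bellman equation
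\[
 g_t=\max_{j^{-1}I\le b\le jI}\bigl(\tr(bD^2g)+(\det b)^{1/N}f\bigr),
\]
where $b$ ranges over symmetric $n\times n$ matrices. By the Evans--Krylov theory \cite{K2}, it has a solution $g_j\in C^{2,1}(D)\cap C(\overline D)$ that vanishes on the parabolic boundary. By the maximum principle, $g_j\ge0$.

The Krylov--Tso estimate \cite{T} says that any $g\in C^{2,1}(D)\cap C(\overline D)$ vanishing on the parabolic boundary satisfies
\[
 (\sup g)^N\le C\int_{\{g_t\ge0,\ D^2g\le0\}}g_t\det(-D^2g).
\]
Take $g=g_j$, and consider a point of the domain of integration. For the maximizing $b$, the arithmetic-geometric mean inequality gives
\[
 (\det b)^{1/N}f=g_t+\tr(b(-D^2g))\ge N\bigl(g_t\det b\,\det(-D^2g)\bigr)^{1/N}.
\]
Thus the integrand is at most $f^N$. Hence $g_j\le Cm$, with $C$ independent of $j$.

Let $g$ be a weak-$*$ limit of a subsequence. Then
\[
 g_t-\tr(bD^2g)\ge(\det b)^{1/N}f
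\]
in the sense of distributions for every constant $b>0$, and hence for every constant $b\ge0$. Mollifying at a small scale, we obtain a smooth function $z^i$ on $B^n(0,2)\times[-1,1]$ such that $0\le z^i\le Cm$ and
\begin{equation}\label{krylov}
 z^i_t-\tr(bD^2z^i)\ge(\det b)^{1/N}\,1_{\pi_i(E)}\qquad\text{for every $b\ge0$.}
\end{equation}
Replacing $b$ by large multiples of $b$ shows that $z^i$ is concave in the space variables. Therefore $|Dz^i|\le Cm$ on $\overline B{}^n(0,1)\times[-1,1]$.

Let $\hat z=\sum_iz^i\circ\pi_i$. Given $a\in\Aa_\nu$, let $a_i\ge0$ be the matrix obtained by deleting the $i$th row and column. The adjugate of $a$ is $\nu\otimes\nu$ times the product of the nonzero eigenvalues of $a$. Thus $\det a_i\ge\Lambda^{-n}\nu_i^2$. Since $\nu_i^2\ge1/N$ for some $i$, \eqref{krylov} gives
\[
 \hat z_t-\tr(aD^2\hat z)\ge\sum_i(\det a_i)^{1/N}\ge(N\Lambda^n)^{-1/N}\qquad\text{on }E.
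\]
Now let $z=(N\Lambda^n)^{1/N}\hat z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Choose a smooth function $\chi$ with $0\le\chi\le2$ such that $\chi=0$ on $\overline Q_{R-\rho}$, $\chi=2$ on the whole topological boundary of $Q_R$, and
\[
 |D\chi|^2+|D^2\chi|+|\chi_t|\le C\rho^{-2}.
\]
Let $z$ be given by the Barrier Lemma with $m=c_1\rho^3$. Let
\[
 \phi=r\bigl(1+\rho-\chi-K\rho^{-2}z\bigr),
\]
where $K=K(n,\Lambda)$ is specified below. Once $K$ is fixed, we take $c_1$ so small that $K\rho^{-2}(z+|Dz|)\le\rho$. Then
\begin{gather*}
 \phi\le(1+\rho)r\quad\text{and}\quad|D\phi|\le Cr/\rho\quad\text{on }\overline Q_R,\\
 \phi\ge r\quad\text{on }\overline Q_{R-\rho},\qquad\phi<0\quad\text{on }\partial Q_R.
\end{gather*}
Here and below, $C$ does not depend on $K$.

Suppose that the conclusion fails. Consider $\Psi=|x+v-y|-\phi(x,t)$ on the set of triples with $(x,t)\in X\cap\overline Q_R$ and $y\in Y(t)$. The subset where $\Psi\le0$ is nonempty. It is compact, since $|x-y|\le4r$ there. Thus $\Psi$ attains a nonpositive minimum at some $(x_0,y_0,t_0)$. With $d=|x_0+v-y_0|$, we have
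\[
 r/5\le d\le\phi(x_0,t_0)\le(1+\rho)r.
\]
Hence $(x_0,t_0)$ lies in $E$ and in the open cylinder $Q_R$.

Furthermore, $|v|\le10d$, and $\gamma=d+|D\phi|\le Cr/\rho\le Cc_1$. If $c_1$ is small, Proposition~\ref{distance} gives an $a\in\Aa$ with
\[
 \phi_t-\tr(aD^2\phi)\ge-Cr\rho^{-2}\qquad\text{at }(x_0,t_0).
\]
On the other hand, since $(x_0,t_0)\in E$, the Barrier Lemma gives
\[
 \phi_t-\tr(aD^2\phi)\le(C-K)r\rho^{-2}\qquad\text{at }(x_0,t_0).
\]
For large $K$, this is a contradiction.
\end{proof}

\section{Smooth Speeds}\label{smooth-section}

It remains to prove the last assertion of Theorem~\ref{main}. Since the level set is now known to be a graph almost everywhere, this follows by a standard argument (compare \cite{S}) from two published results.

First, viscosity solutions of uniformly parabolic equations $w_t=H(x',t,D^2w)$ with continuous $H$ have a second order parabolic Taylor expansion almost everywhere \cite{CKS}.

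Second, suppose that $0$ solves $v_t=H(x',t,v,Dv,D^2v)$ in a unit cylinder, and that $H$ is $C^2$ and uniformly parabolic for $(v,Dv,D^2v)$ near $0$. Then every viscosity solution with sufficiently small supremum norm is $C^{2,\alpha}$ in the interior \cite{YW}. The required smallness depends only on the dimension, the exponent, the interior region, and the bounds on $H$.

\begin{proposition}\label{smooth}
Suppose that $F$ is smooth and that $w$ is a $C^{1,\alpha}$ viscosity solution of \eqref{graph}. Then $w$ is smooth on an open set of full Lebesgue measure.
\end{proposition}

\begin{proof}
Since $w$ and $Dw$ are continuous, the first result applies to $w$. Suppose that $w$ has a Taylor polynomial $P$ at a point, which we take to be the origin. Then $P$ satisfies \eqref{graph} at the origin, and
\[
 v_r(x',t)=r^{-2}(w-P)(rx',r^2t)
\]
tends to $0$ uniformly on $B^n(0,1)\times(-1,1)$ as $r\to0$.

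The function $v_r$ solves an equation $v_t=H_r(x',t,v,Dv,D^2v)$. The $H_r$ converge smoothly on compact sets to a uniformly elliptic function $H_0(D^2v)$ with $H_0(0)=0$. The linearization of the limit equation at $0$ has constant coefficients, so it has a bounded right inverse between parabolic H\"older spaces. By the implicit function theorem, for small $r$ the equation for $v_r$ has a classical solution $\psi_r$, with $\psi_r\to0$ in the parabolic $C^{8,\alpha}$ norm.

Apply the second result to $v_r-\psi_r$. It shows that $w$ is $C^{2,\alpha}$ near the origin. By Schauder theory, $w$ is smooth there.
\end{proof}

The map $(x',t)\mapsto(x',w(x',t),t)$ is locally Lipschitz for the parabolic metrics, so it takes Lebesgue null sets to $\Pp$-null sets. The regular set is covered by countably many such graphs. Thus if $F$ is smooth, the points of $\{u=c\}$ near which it is not a smooth graph form a relatively closed $\Pp$-null set. By Claim~\ref{claim-dense}, the smooth points are dense. This finishes the proof of Theorem~\ref{main}.

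\end{document}
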